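\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bJ}{\mathbf J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hR}{\widehat R_p}
\newcommand{\THF}{\widehat{HF}_G}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}

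\title{The $\Z/p\Z$ localization isomorphism for Lagrangian\\ correspondences and symplectic group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime. Shelukhin and Zhao, following Seidel, recovered the filtered Floer cohomology of a symplectomorphism from the Tate Floer cohomology of its $p$-th power. We extend their isomorphism from maps to Lagrangian correspondences. It is a consequence of a localization theorem for symplectic $\Z/p\Z$-actions, which holds in the exact and aspherical settings with no hypothesis on the normal bundle: Tate Floer cohomology is the Floer cohomology of the fixed locus, twisted by the inverse Euler class of the normal index. The twisting can be removed when the normal polarization is stably real or of tangential type, and for every $p$ we give an example where it cannot. The proof cuts down the moduli spaces at a dense collection of action levels, until only strips near the fixed locus remain. As an application we obtain a rank inequality for the knot Floer homology of cyclic branched covers of any prime power order.
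\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$, put $G=\Z/p\Z$, and take all cohomology with coefficients in $\F_p$. Let $\cK=\F_p((u))$, and let $\hR=\cK\oplus\cK\theta$ be the completed Tate cohomology of a point. Let $\phi$ be an exact symplectomorphism of a Liouville domain, or a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold. Extending work of Seidel \cite{Se} for $p=2$, Shelukhin and Zhao \cite[Theorem 1, Corollary 1.4]{SZ} used the equivariant pants product to obtain an isomorphism
\begin{equation}\label{eq:SZ}
HF(\phi)^I\otimes\hR\cong\THF(\phi^p)^{pI}
\end{equation}
in generic action windows $I$. Filtered versions for Hamiltonian diffeomorphisms were then proved by Shelukhin \cite{Sh} on monotone manifolds, and by Bai and Xu \cite[Theorem M]{BX} on all closed symplectic manifolds; see \cite{BSWX} for applications. Rezchikov \cite{Re} gave a homotopical refinement under additional topological hypotheses.

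These results are specific to iterated maps. For a general $G$-action on a pair of exact Lagrangians, localization depends on the normal bundle of the fixed locus. When $p=2$, Seidel and Smith \cite{SS} treated stably trivial normal data. Large \cite{La} proved a general theorem with twisted coefficients, and removed the twisting when the normal and tangent data agree. Alishahi, Hendricks and Mak \cite{AHM} treated stably real normal data. For odd $p$, Bao, Lawson and Mak \cite{BLM} recently proved the Smith inequality in the stably trivial case, leaving the general case open. The introduction of \cite{AHM} points out that the real and tangential cases are missing for odd $p$.

In this paper we prove the general localization theorem, together with its real and tangential cases, for every prime and in action windows. In particular, we show that \eqref{eq:SZ} does not depend on $\phi$ being a map.

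For a Lagrangian correspondence $L\subset M^-\times M$ and $k\ge1$, put
\[
L^{(k)}=\big((M^-\times M)^k,\ L^k,\ \Delta_k\big),\qquad
\Delta_k=\{(x_i,y_i)_{i\in\Z/k\Z}\mid y_i=x_{i+1}\}.
\]
The points of $L^k\cap\Delta_k$ are the $k$-periodic orbits of the relation $L$. We write $HF(L^{(k)})$ for the Floer cohomology of this pair of Lagrangians. No assumption is made on the geometric compositions of $L$ with itself. We consider three cases.
\begin{enumerate}[label=(\alph*)]
\item $M$ is a Liouville manifold and $L$ is closed and exact. If $p$ is odd, $L$ is oriented and $TL\oplus\mathrm{pr}_1^*TM$ is given a spin structure.
\item $L$ is the graph of an exact symplectomorphism of a Liouville domain, extended to the completion by a Hamiltonian flow of sufficiently small nonzero slope.
\item $M$ is closed and symplectically aspherical, and $L$ is Hamiltonian isotopic to the diagonal in $M^-\times M$. Here we use the class of contractible loops.
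\end{enumerate}
The setting of \cite{SZ} consists of (b) and the graphs in (c). Here are two consequences of our results, proved in Section~\ref{sec:app}. A window $I=(a,b)$, with $-\infty\le a<b\le\infty$, is \emph{admissible} if its endpoints are not critical values of the action.

\begin{cor}\label{cor:smith}
In cases (a), (b) and (c), if $r\ge1$ and $p^rI$ is admissible for $L^{(p^r)}$, then
\[
\dim HF(L^{(1)})^I\le\dim\big(HF(L^{(p^r)})^{p^rI}\big)^G\le\dim HF(L^{(p^r)})^{p^rI}.
\]
\end{cor}

\begin{cor}\label{cor:knot}
Let $K$ be a nullhomologous knot in a closed connected oriented $3$-manifold $Q$ with $H_1(Q;\F_p)=0$. Let $\widetilde K$ be its preimage in the cyclic branched cover $\widetilde Q$ of order $p^r$. Then
\[
\dim\widehat{HFK}(Q,K;\F_p)\le\dim\widehat{HFK}(\widetilde Q,\widetilde K;\F_p).
\]
\end{cor}

For $p=2$, Corollary~\ref{cor:knot} is due to Hendricks \cite{He} when $Q=S^3$, and to Large \cite{La} in general.

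The pants product is not available for a general correspondence, and our proof is of a different kind. Choose an equivariant map $f$ from the symplectic manifold to a representation $V$ with $V^G=0$, whose zero set is the fixed locus. We require a Floer strip to satisfy a small perturbation of the equation $f=0$ each time its action crosses one of finitely many levels. Since a level is crossed at most once, these conditions are compatible with breaking, and they define a new complex. It receives a chain map from the old one whose diagonal entries are powers of the Euler class of $V$. Hence the two have the same Tate cohomology. If the levels are dense enough, unique continuation forces every remaining strip into a small neighborhood of the fixed locus, where the equation can be taken to be linear in the normal directions. We never need to make an invariant almost complex structure regular.

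Inverting Euler classes to remove the complement of a fixed locus is a classical idea \cite[Chapter III]{tD}. A twisted Floer complex of the fixed locus was proposed in \cite{SS} and constructed for $p=2$, by a different method, in \cite{La}, after Kronheimer and Mrowka \cite{KM}. We take from \cite{SS} the preparation of normal data by stabilization and Hamiltonian isotopy, and from \cite{La} the idea of computing the tangential case in a Cartesian power.

We turn to the main statements. The first, for $k=1$ and $L$ a graph, gives \eqref{eq:SZ}.

\begin{thm}\label{thm:corr}
Let $L$ be as in (a), (b) or (c), let $k\ge1$, and let $G$ act on $L^{(kp)}$ by shifting the indices by $k$. If $pI$ is admissible for $L^{(kp)}$, then
\[
HF(L^{(k)})^I\otimes\hR\cong\THF(L^{(kp)})^{pI}.
\]
In case (c), the left side is summed over the free homotopy classes with trivial $p$-th power. This is just the contractible class if $\pi_1(M)$ has no $p$-torsion.
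\end{thm}

The general results concern a \emph{$G$-triple} $\bX=(X,L_0,L_1)$: a symplectic $G$-manifold with two invariant Lagrangians, subject to the compactness, asphericity and orientation conditions of Section~\ref{sec:triples}. Its fixed loci form a triple $\bY=(Y,K_0,K_1)$. Their normal bundles form the \emph{normal polarization} $\nu=(N,\Lambda_0,\Lambda_1)$. In Section~\ref{sec:twisted} we construct a filtered differential on $CF(\bY)\otimes\hR$ from $\bY$ and $\nu$ alone. We denote its cohomology by $HF(\bY;\nu)$.

\begin{thm}\label{thm:loc}
For every $G$-triple with $L_0$ transverse to $L_1$, and every admissible window $I$,
\[
\THF(\bX)^I\cong HF(\bY;\nu)^I.
\]
\end{thm}

Call two polarizations \emph{equivalent} if they become homotopic after adding complexifications of real $G$-bundles (Definition~\ref{df:pol}). Let $\ft=(TY,TK_0,TK_1)$, and let $\rho$ be the real reduced regular representation of $G$.

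\begin{thm}\label{thm:untwist}
\begin{enumerate}[label=(\roman*)]
\item Two $G$-triples with the same fixed triple and equivalent normal polarizations have isomorphic Tate Floer cohomology in every window admissible for both.
\item Suppose that $Y$ is the disjoint union of two open sets, possibly empty, with $\nu$ equivalent to $0$ on the first and to $\ft\otimes\rho$ on the second. Then for every admissible $I$,
\[
\THF(\bX)^I\cong HF(\bY)^I\otimes\hR,\qquad \dim HF(\bY)^I\le\dim\big(HF(\bX)^I\big)^G.
\]
\item For every $p$ there is an exact $G$-triple with $HF(\bX)=0$ whose fixed triple is $(T^*S^3,S^3,S^3)$. Thus (ii) fails without a hypothesis on $\nu$.
\end{enumerate}
\end{thm}

All these isomorphisms are $\cK$-linear and ungraded. For any finite collection of admissible windows, they can be chosen to commute with the comparison maps between windows.

\section{Lagrangian pairs with symmetry}\label{sec:triples}

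Manifolds may have components of different dimensions. We fix a generator $g$ of $G$.

\begin{df}
A \emph{triple} $\bX=(X,L_0,L_1)$ consists of a symplectic manifold $(X,\omega)$, two properly embedded Lagrangians, and the following data.
\begin{enumerate}[label=(A\arabic*)]
\item A compatible almost complex structure $J_\infty$ with complete metric, for which there are $\delta,C>0$ with two properties. First, $|\int v^*\omega|\le C\ell^2$ for every disc $v$ with boundary of length $\ell<\delta$, and for every half-disc $v$ with straight side on one of the $L_i$ and round side of length $\ell<\delta$. Second, all paths of length less than $\delta$ from $L_0$ to $L_1$ lie in one compact set.
\item A union $\cP$ of components of the space of paths from $L_0$ to $L_1$, and an action functional $\cA\colon\cP\to\R$ with $d\cA_\gamma(\xi)=\int_0^1\omega(\xi,\dot\gamma)\,dt$.
\item If $p$ is odd, a coherent orientation (Appendix~\ref{app}).
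\end{enumerate}
It is a \emph{$G$-triple} if $G$ acts preserving all these data. The constant paths in $\cP$ are the \emph{generators}, and their actions form the \emph{spectrum}.
\end{df}

The first property in (A1) excludes bubbling. It holds for closed manifolds, and for Liouville manifolds with closed or conical Lagrangians, whenever $\omega$ vanishes on spheres and on discs with boundary on $L_i$. Indeed, short loops and arcs then bound small discs \cite{Si}, and all fillings have the same area. It is preserved by products, and by applying a bi-Lipschitz symplectomorphism to one of the Lagrangians.

It follows that $L^{(k)}$ is a triple in cases (a), (b) and (c). In case (b), the second property in (A1) holds because $\phi$ is Lipschitz and $\phi^k$ moves points near infinity a large distance. In cases (a) and (b), $\cP$ is the whole path space and $\cA$ is defined using primitives. In case (c), the isotopy identifies the path space, up to homotopy, with the free loop space of $M$, and $\cP$ is the contractible component.

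The fixed loci $Y=X^G$ and $K_i=L_i^G$ form a triple $\bY$, with path space $\cP^G$, the restrictions of $J_\infty$ and $\cA$, and the induced orientation of Appendix~\ref{app}. Along $Y$ there is a symplectically orthogonal splitting $TX=TY\oplus N$, where $N$ is the sum of the nontrivial isotypic components. We put $\Lambda_i=TL_i\cap N$.

\begin{df}\label{df:pol}
A \emph{polarization} on $\bY$ is a symplectic $G$-vector bundle over $Y$ without nonzero invariant vectors, together with invariant Lagrangian subbundles over $K_0$ and $K_1$. A Euclidean $G$-bundle $E$ over $Y$ without nonzero invariant vectors defines the polarization
\[
E_\C=(E\otimes\C,\ E|_{K_0},\ iE|_{K_1}).
\]
Polarizations $\nu,\nu'$ are \emph{equivalent} if, for some $E,E'$ of bounded rank, $\nu\oplus E_\C$ and $\nu'\oplus E'_\C$ become isomorphic after homotopies of their invariant Lagrangian subbundles.
\end{df}

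By polar decomposition, complex $G$-bundles with invariant totally real subbundles give the same equivalence classes.

Every $G$-triple can be made transverse by a small invariant Hamiltonian perturbation, as follows. Make $K_0$ transverse to $K_1$ inside $Y$, and extend the Hamiltonian invariantly. Near each fixed intersection point, add a small multiple of the squared normal distance. The remaining intersection points then form a compact set on which $G$ acts freely, and we perturb there. The last two steps do not change $\bY$.

\section{The equivariant Floer cohomology}\label{sec:eq}

We use the Morse--Smale pair on $S^\infty\subset\C^\infty$ from \cite[Section 4]{SZ}. Its flow commutes with the free action of $G$ and with the shift $\tau(z_0,z_1,\dots)=(0,z_0,z_1,\dots)$, and it preserves the coordinate subspheres. The critical points of each index form one $G$-orbit. The shift raises the index by two and identifies the corresponding spaces of flow lines. Write $C^*(S^\infty)$ for the Morse cochain complex, completed with respect to degree.

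Call a family parametrized by $S^\infty$ \emph{symmetric} if it is $G$-equivariant, $\tau$-invariant, and smooth on every finite-dimensional sphere. A bounded symmetric family of vectors or tensors can take any prescribed value at a given point $z$. Indeed, after shifting we may assume that $z=(z_0,\dots,z_l,0,\dots)$ with $z_0\ne0$. For a bump function $h$ with small support around $(z_0,\dots,z_l)$, the sum $\sum_{k\ge0}h(z'_k,\dots,z'_{k+l})$ is a $\tau$-invariant function of $z'$, and at most one term is nonzero. Multiply it by the prescribed value and sum over $G$. Generic choices below are made in Banach spaces of rapidly convergent sums of such families, so they can be taken uniformly small on $S^\infty$.

Let $\bX$ be a transverse $G$-triple. A \emph{Floer datum} is a symmetric family $\bJ=(J_{t,z})$, with $t\in[0,1]$ and $z\in S^\infty$, of almost complex structures on $X$. We require them to be uniformly bounded and uniformly $\omega$-tame in the metric of (A1), and compatible with $\omega$ at the generators. A \emph{trajectory} is a pair $(w,v)$, where $w$ is a negative gradient line in $S^\infty$ and $v\colon\R\times[0,1]\to X$ is a finite energy solution of
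\begin{equation}\label{eq:floer}
\partial_sv+J_{t,w(s)}(v)\,\partial_tv=0,\qquad v(s,\cdot)\in\cP.
\end{equation}
As $s\to\pm\infty$ it converges to pairs $(z_\pm,x_\pm)$ of a critical point and a generator. Counting trajectories which are rigid modulo translation, with input at $+\infty$, defines a differential on
\[
CF_G(\bX)=\big(C^*(S^\infty)\otimes CF(\bX)\big)^G.
\]
This is a finitely generated free module over $\F_p[[u]]$, where $u$ acts by $\tau$. The differential is linear and does not increase action. Taking the subquotient with actions in $I$ and inverting $u$, we obtain the Tate complex, with cohomology $\THF(\bX)^I$.

For $L=\{(x,\phi(x))\}$ and $\bX=L^{(p)}$, this is the group $\THF(\phi^p)^I$ of \cite{SZ}. To see this, cut the cylinders of \cite[Section 6]{SZ} into $2p$ strips and reflect every other one. After rescaling, they become the solutions of \eqref{eq:floer} for a Floer datum of product type.

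We use the following standard properties of the construction; see \cite{SS}, \cite[Section 4]{Se} and \cite[Section 6]{SZ}. The $C^0$ bound needed when $X$ is noncompact is given in Lemma~\ref{lma:holder}.
\begin{enumerate}[label=(F\arabic*)]
\item Trajectories with constant $v$ are regular, and a generic small perturbation of $\bJ$ makes all trajectories regular. If those contained in the closure of an invariant open set are already regular, the perturbation can be taken to vanish there. This follows from the density of regular points on a nonconstant strip \cite{FHS}.
\item The group $\THF(\bX)^I$ is independent of $\bJ$. It is unchanged by compactly supported invariant Hamiltonian isotopies of $L_0$ or $L_1$ along which $I$ stays admissible. These identifications commute with comparison maps. In particular, small perturbations define the group for nontransverse triples.
\item If an invariant family $(J_t)$ is regular in the ordinary sense, then it is a regular Floer datum, and $CF_G(\bX)$ is the group cohomology complex of the $G$-complex $CF(\bX)$.
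\item The complex $CF_G(\bX)^I/u$ is the cone of a map inducing $1-g$ on $HF(\bX)^I$.
\end{enumerate}
The cone in (F4) has cohomology of dimension $2\dim(HF(\bX)^I)^G$. Reduction modulo $u$ cannot increase the rank of a matrix, so
\begin{equation}\label{eq:smith}
\dim_\cK\THF(\bX)^I\le2\dim\big(HF(\bX)^I\big)^G.
\end{equation}

\section{Action and energy estimates}

Throughout this section $\bX$ is a transverse $G$-triple. Along a trajectory,
\begin{equation}\label{eq:action}
\frac d{ds}\cA(v(s,\cdot))=\int_0^1\omega(\partial_sv,\partial_tv)\,dt,
\end{equation}
and the integrand is uniformly comparable to $|dv|^2$. Hence the energy $\int v^*\omega$ is at most the diameter $E_0$ of the spectrum. The derivative \eqref{eq:action} vanishes only when $v(s,\cdot)$ is a generator. Therefore \emph{a level outside the spectrum is crossed at most once, and with positive derivative}.

The next estimate involves no derivatives of $\bJ$. This is why it is uniform over $S^\infty$.

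\begin{lma}\label{lma:holder}
The strips of all trajectories lie in a compact set and are uniformly H\"older continuous. The compact set and the constants depend on $\bJ$ only through its uniform bound and taming constant.
\end{lma}

\begin{proof}
Fix a point of $\R\times[0,1]$. For $r<\half$, let $E(r)$ be the energy of $v$ within distance $r$ of this point, and let $\ell(r)$ be the length of the image of the circle or arc at distance $r$. We have $E(r)\le C_1\ell(r)^2$, by (A1) if $\ell(r)<\delta$ and by $E(r)\le E_0$ otherwise. The Cauchy--Schwarz inequality gives $\ell(r)^2\le C_2rE'(r)$. Hence $E(r)\le E_0(2r)^{1/(C_1C_2)}$, and Morrey's lemma gives the H\"older bound.

The set of $s$ for which $v(s,\cdot)$ has length at least $\delta$ has uniformly bounded measure. For all other $s$, this path lies in the compact set of (A1). So $v$ stays within a bounded distance of that set, and the metric is complete.
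\end{proof}

Choose an embedding $e\colon X\to\R^d$. Let $f_X(x)$ be the projection of $\sum_m e(g^{-m}x)\otimes g^m$ to $\C^d\otimes_\R\rho$. Then $f_X$ is a smooth equivariant map to a complex representation without invariants, and its zero set is $Y$. Call a set of levels \emph{$\epsilon$-dense} if it meets every interval of length $\epsilon$ in the convex hull of the spectrum.

\begin{prop}\label{prop:confine}
Let $J=(J_t)$ be a Floer datum independent of $z$, hence invariant, and not necessarily regular. Let $U_0\subset X$ be an open set which contains the fixed generators and all finite energy $J$-strips of $\bY$, and whose closure contains no other generator. Then there is $\epsilon>0$ with the following property.

Let $\|\bJ-J\|_{C^0}<\epsilon$, and let $(w,v)$ be a trajectory for $\bJ$ with $v$ nonconstant. Suppose that $|f_X(v(s,\half))|<\epsilon$ whenever $\cA(v(s,\cdot))$ belongs to a given $\epsilon$-dense set. Then $v$ lies in $U_0$.
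\end{prop}

\begin{proof}
Suppose there are counterexamples $v_n$ with $\epsilon_n\to0$. Let $O$ be a union of small open balls around the nonfixed generators, whose closures are disjoint from each other and from $\overline U_0$. The two limits of $v_n$ have different actions, so $v_n$ does not lie in one ball. Being connected, it contains a point outside $U_0\cup O$. Translate so that this point has $s=0$.

By Lemma~\ref{lma:holder}, a subsequence converges locally uniformly, and weakly in $W^{1,2}_{\rm loc}$, to a map $v$ which passes through a point outside $U_0\cup O$. The coefficients in \eqref{eq:floer} converge locally uniformly, so $v$ is a continuous weak solution for $J$, of finite energy. On small discs and half-discs, continuity makes the equation a small perturbation of the standard one. The Calder\'on--Zygmund inequality then gives $v\in W^{1,r}_{\rm loc}$ for some $r>2$, and so $v$ is smooth. It is nonconstant, since every generator lies in $U_0\cup O$.

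Choose an open interval $\Sigma$ on which the path $v(s,\cdot)$ is nonconstant. Over any $[s',s'']\subset\Sigma$ with $s'<s''$, the strip $v$ has positive energy. By lower semicontinuity and \eqref{eq:action}, the action of $v_n$ increases there by an amount bounded away from zero. So for large $n$ it crosses one of the given levels at some $s_n\in[s',s'']$. Passing to the limit, we find $s\in[s',s'']$ with $f_X(v(s,\half))=0$.

It follows that $v(\Sigma\times\{\half\})\subset Y$. The two $J$-strips $v$ and $gv$ therefore agree on a segment, so they coincide by the Carleman similarity principle \cite{FHS}. Thus $v$ is a strip of $\bY$ and lies in $U_0$, a contradiction.
\end{proof}

\section{Cutting at action levels is invertible}\label{sec:cut}

Fix a regular Floer datum. For an invariant open set $U\subset X$, let $\cM_U$ be the collection of spaces of parametrized trajectories whose strips, together with their limits, lie in $U$.

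\begin{df}
A \emph{cut} $\fc$ consists of:
\begin{itemize}
\item a map $\pi$, which is either the identity or an invariant projection $U\to Y$ taking the strips of $\cM_U$ to Floer strips of $\bY$ with the same limits;
\item finitely many levels $c_j$, none of which is the action of a generator in the target of $\pi$;
\item a complex representation $V$ with $V^G=0$, a smooth equivariant map $f\colon U\to V$, and symmetric maps $\eta_j\colon S^\infty\to V$.
\end{itemize}
\end{df}

If $\cA(x_-)<c_j<\cA(x_+)$, let $s_j$ be the unique time at which $\cA(\pi v(s_j,\cdot))=c_j$. It is a smooth function of the trajectory. Put
\[
\sigma_j(w,v)=f\big(v(s_j,\half)\big)-\eta_j\big(w(s_j)\big)\in V.
\]
This function is equivariant, and invariant under translation and shift. For levels which are not crossed, put $s_j=-\infty$ if $c_j<\cA(x_-)$, and $s_j=+\infty$ if $c_j>\cA(x_+)$.

Let $\cM$ be a collection of submanifolds of $\cM_U$. The cut is \emph{transverse} to $\cM$ if, for every set $S$ of crossed levels, $0$ is a regular value of $(\sigma_j)_{j\in S}$ on $\cM$. This holds for generic $\eta_j$ by the Sard--Smale theorem, because the values $\eta_j(w(s_j))$ can be varied independently. Let $\cM^\fc\subset\cM$ be the locus where $\sigma_j=0$ for all crossed levels. It is oriented using the complex orientation of $V$. No condition is imposed when $v$ is constant.

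A \emph{system} is a collection $\cM$ obtained from some $\cM_U$ by finitely many successive transverse cuts, such that the pieces of every broken limit of its trajectories again belong to $\cM$. For example, $\cM_X$ is a system.

We record why cuts are compatible with compactness and gluing. In a broken trajectory, each level between the actions of the two ends is crossed by exactly one piece, with positive derivative. So for nearby trajectories, $s_j$ and $\sigma_j$ are determined by the restriction to a compact part of that piece. The equations $\sigma_j=0$ therefore pass to the pieces of a limit, and a transverse cut of a system is a system.

Conversely, near a once-broken regular trajectory, the gluing theorem parametrizes all trajectories by the two pieces and a large gluing length. As the length tends to infinity, the glued solution converges on compact parts of each piece, together with its first derivatives with respect to the pieces (compare \cite{FOOO2}). Hence the cut equations converge in $C^1$ to those on the pieces. By the implicit function theorem, a once-broken trajectory with rigid, transversally cut pieces is the limit of exactly one end of a one-dimensional cut space. This is the usual argument for incidence conditions. Since $V$ is complex, it introduces no signs.

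Consequently every system defines a complex $C(\cM)$ over $\F_p[[u]]$, filtered by action, on the generators in $U$. Call a filtered $\F_p[[u]]$-linear chain map a \emph{Tate equivalence} if it is a quasi-isomorphism on each graded piece of the action filtration after inverting $u$. The filtration is finite, so such a map induces isomorphisms of Tate cohomology in all windows.

\begin{prop}\label{prop:cut}
If a cut $\fc$ is transverse to a system $\cM$, then there is a Tate equivalence $\Phi\colon C(\cM)\to C(\cM^\fc)$.
\end{prop}

\begin{proof}
Choose a smooth function $\beta\colon\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put $\beta(+\infty)=1$. Choose symmetric maps $\zeta_j\colon S^\infty\to V$. Consider the \emph{parametrized} trajectories in $\cM$ which satisfy
\begin{equation}\label{eq:phi}
(1-\beta(s_j))\,\sigma_j(w,v)+\beta(s_j)\,\zeta_j(w(0))=0\qquad\text{for all $j$ with }c_j>\cA(x_-).
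\end{equation}
When $s_j=+\infty$, this means $\zeta_j(w(0))=0$.

These equations are transverse for generic $\zeta_j$. Indeed, those with $\beta(s_j)>0$ are made transverse by varying $\zeta_j$. If $\beta(s_j)=0$, then also $\beta'(s_j)=0$, so the linearization is $d\sigma_j$. These are jointly surjective because $\fc$ is transverse.

Examine a broken limit of solutions of \eqref{eq:phi}. Call the piece containing $s=0$ principal. A level crossed by a piece escaping to $-\infty$ has $s_j\to-\infty$, and its equation becomes $\sigma_j=0$. So such pieces lie in $\cM^\fc$. A level crossed by a piece escaping to $+\infty$ has $s_j\to+\infty$. Its equation becomes $\zeta_j(w(0))=0$, which is exactly what \eqref{eq:phi} requires of the principal piece. So the principal piece satisfies \eqref{eq:phi}, and the pieces at $+\infty$ are subject only to the equations of $\cM$.

Dimensions add, and each nonprincipal piece has a free translation action. Hence the zero-dimensional solution spaces are finite, and we let $\Phi$ count them. The ends of the one-dimensional spaces correspond, by the gluing argument above, to configurations with one rigid nonprincipal piece. This gives $d^\fc\Phi=\Phi d$. The map $\Phi$ is filtered by \eqref{eq:action}, and $\F_p[[u]]$-linear by shift invariance.

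On a graded piece only constant strips contribute, so both complexes and $\Phi$ split over the $G$-orbits of generators. A free orbit contributes $C^*(S^\infty)$, whose cohomology $\F_p$ is killed by $u$. A fixed generator $x$ contributes the Morse complex of $BG$. On it, $\Phi$ counts the flow lines with $\zeta_j(w(0))=0$ for each of the $m$ levels above $\cA(x)$. This is the Morse description of the cup product with the Euler class of $S^\infty\times_GV^{\oplus m}$. Since $V$ is a sum of nontrivial characters, this class is a nonzero multiple of a power of the generator of $H^2(BG;\F_p)$. Multiplication by it is injective with finite-dimensional cokernel, so it becomes invertible once $u$ is inverted.
\end{proof}

\section{The twisted complex of the fixed locus}\label{sec:twisted}

Let $\bY$ and $\nu=(N,\Lambda_0,\Lambda_1)$ come from a transverse $G$-triple. Choose a regular compatible family $J_Y=(J_{Y,t})$ on $Y$, equal to $J_\infty$ outside a compact set. Let $Z\subset Y$ be a compact set containing $K_0\cap K_1$ and all $J_Y$-strips. Since there is no bubbling, the derivatives of these strips are uniformly bounded. From now on we use $\nu$ only over a neighborhood of $Z$.

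Choose invariant compatible complex structures $I_t$ and an invariant connection $\nabla$ on $N$. Choose also an equivariant fibrewise real-linear injection $\iota\colon N\to V$ into a complex representation with $V^G=0$. For a $J_Y$-strip $q$, let
\[
D_q=\nabla_s+I_t\nabla_t
\]
act on sections of $q^*N$ with boundary values in $\Lambda_0$ and $\Lambda_1$. Given levels $c_j$ outside the spectrum of $\bY$, let $s_j$ be the times at which the action of $q$ crosses them.

\begin{lma}\label{lma:linear}
There are $\epsilon,C>0$ such that, if the levels are $\epsilon$-dense, then
\begin{equation}\label{eq:linear}
\sup|\xi|\le C\Big(\sup|D_q\xi|+\max_j|\iota\,\xi(s_j,\half)|\Big)
\end{equation}
for every $q$ and every section $\xi$ tending to zero at both ends. The maximum is over the crossed levels, and is zero if there are none.
\end{lma}

\begin{proof}
Otherwise there are $\epsilon_n\to0$ and pairs $(q_n,\xi_n)$ with $\sup|\xi_n|=1$, for which the bracket tends to zero. Translate so that the supremum is attained at $s=0$. By compactness and local elliptic estimates, a subsequence converges locally uniformly to $(q,\xi)$, where $\xi$ is bounded and nonzero, and $D_q\xi=0$.

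If $q$ is nonconstant, then the crossing times accumulate at every point of some interval, as in Proposition~\ref{prop:confine}. So $\xi$ vanishes on a segment, and hence everywhere. If $q$ is constant, then $I_t\partial_t$ is self-adjoint, and it is invertible because $\Lambda_0$ and $\Lambda_1$ are transverse. Expansion in its eigenfunctions shows that a bounded solution is zero. In both cases we have a contradiction.
\end{proof}

Let $B_{t,z}\colon TY\to N$ be a bounded symmetric family of bundle maps which vanish at the generators and satisfy $BJ_Y+IB=0$. In the splitting given by $\nabla$, the formula
\[
J^B(a,b)=(J_Ya,\ Ib+Ba)
\]
defines almost complex structures on the total space of $N$. Their trajectories are the tuples $(w,q,\xi)$, where $q$ is a $J_Y$-strip, $\xi$ tends to zero at both ends, and
\begin{equation}\label{eq:tw1}
D_q\xi=-B_{t,w(s)}\,\partial_tq.
\end{equation}
For bounded symmetric maps $\eta_j\colon S^\infty\to V$, we impose at each crossed level the condition
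\begin{equation}\label{eq:tw2}
\iota\,\xi(s_j,\half)=\eta_j(w(s_j)).
\end{equation}

\begin{df}
These choices form a \emph{twisting datum} if \eqref{eq:linear} holds, the solutions of \eqref{eq:tw1} are regular, and every subset of the conditions \eqref{eq:tw2} is transverse on them. The \emph{twisted complex} is $CF(\bY)\otimes\hR$, with differential counting the solutions of \eqref{eq:tw1} and \eqref{eq:tw2} which are rigid modulo translation. Its cohomology in the window $I$ is $HF(\bY;\nu)^I$.
\end{df}

Twisting data exist. If $q$ is constant, then $D_q$ is invertible and $\xi=0$. Suppose that $q$ is nonconstant. A nonzero element $\psi$ of the cokernel of $D_q$ is nonzero at some regular point $(s_0,t_0)$ of $q$, in the sense of \cite{FHS}, whose image is not a generator. A variation $\dot B$ supported near $(t_0,q(s_0,t_0))$, with $\dot B\,\partial_tq=\psi$ at $(s_0,t_0)$, pairs nontrivially with $\psi$. The equations for $w$ and $q$ are already regular, so generic $B$ is regular. Generic $\eta_j$ then give the required transversality.

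The next section shows that the differential squares to zero and that its cohomology does not depend on the twisting datum. Its meaning is as follows. By \eqref{eq:linear}, the operator $\xi\mapsto(D_q\xi,(\iota\,\xi(s_j,\half))_j)$ is injective. Over a space of strips crossing $m$ levels, its cokernels form a $G$-vector bundle of class $V^{\oplus m}-\ind D$. The differential counts the zeros of the section of this bundle given by the right sides of \eqref{eq:tw1} and \eqref{eq:tw2}. In this sense the fixed moduli spaces are weighted by the equivariant Euler class $e(V)^m/e(\ind D)$.

\section{Proof of Theorem \ref{thm:loc}: exchanging two cuts}\label{sec:proof}

Fix any twisting datum.

\emph{Step 1: linear coordinates.} Near $Z$, choose an invariant affine connection on $X$ for which $L_0$ and $L_1$ are totally geodesic. Such connections exist locally by transversality. The condition is convex, so they can be patched and averaged. The exponential map identifies a neighborhood $U_1$ of $Z$ in $N$ with a neighborhood in $X$, equivariantly, and takes $\Lambda_i$ to $L_i$ there. The structure $J^0$, given by $B=0$, is compatible with $\omega$ along $Y$. After shrinking $U_1$, we may assume that $J^0$ is tame on $U_1$ and that all generators in $U_1$ are fixed.

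Choose invariant open sets $Z\subset U_0\Subset U\Subset U_1$. There is a $z$-independent Floer datum $J$ on $X$ which equals $J^0$ near $\overline U$ and restricts to $J_Y$ on $Y$. To construct it, extend $J_Y$ invariantly to $X$ and interpolate with $J^0$. The interpolation uses the Cayley transform centered at $J_\infty$, which identifies the tame structures with a convex set. Let $\epsilon$ be given by Proposition~\ref{prop:confine} for $J$ and $U_0$.

\emph{Step 2: the twisted complex inside $X$.} Multiplying $B$, all $\eta_j$, and $\xi$ by the same positive number does not change the twisted complex. By \eqref{eq:linear}, we may therefore assume that all solutions of \eqref{eq:tw1} and \eqref{eq:tw2} lie in $U_0$, and that $B$ is as small as we wish. Multiply $B$ by an invariant cutoff function equal to $1$ near $\overline U$, extend by $J$, and apply (F1). We obtain a regular Floer datum $\bJ$ with
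\[
\bJ=J^B\ \text{ on }\overline U,\qquad\|\bJ-J\|_{C^0}<\epsilon.
\]
The conditions \eqref{eq:tw2} form a transverse cut $\fb$ of $\cM_U$, with $\pi$ the bundle projection and $f=\iota$. The trajectories of $\cM_U^\fb$ lie in $U_0$, so their broken limits lie in $\overline U_0\subset U$. Hence $\cM_U^\fb$ is a system. Its complex, with $u$ inverted, is exactly the twisted complex. The signs agree by Appendix~\ref{app}.

\emph{Step 3: a global cut.} Let $\fa$ be a cut of $\cM_X$ with $\pi=\mathrm{id}$, $f=f_X$, $\epsilon$-dense levels, and perturbations $\eta'_j$ of norm less than $\epsilon$. Choose the $\eta'_j$ generically. Then $\fa$ is transverse to $\cM_X$, and also to the zero set in $\cM_U$ of every subset of the equations of $\fb$. It follows that $\fa$ is transverse to $\cM_U^\fb$, and that $\fb$ is transverse to $\cM_U^\fa$.

By Proposition~\ref{prop:confine}, every nonconstant strip in $\cM_X^\fa$ lies in $U_0$. Thus $\cM_U^\fa$ is a system. Moreover, $C(\cM_X^\fa)$ is the direct sum of $C(\cM_U^\fa)$ and one copy of $C^*(S^\infty)$ for each free orbit of generators. The projection to $C(\cM_U^\fa)$ is therefore a Tate equivalence. Together with three applications of Proposition~\ref{prop:cut}, this gives Tate equivalences
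\[
CF_G(\bX)=C(\cM_X)\longrightarrow C(\cM_X^\fa)\longrightarrow C(\cM_U^\fa)\longrightarrow C(\cM_U^\fa\cap\cM_U^\fb)\longleftarrow C(\cM_U^\fb).
\]
This proves Theorem~\ref{thm:loc}, for every twisting datum and for all windows at once. \qed

\section{Removing the twisting: proofs of Theorems \ref{thm:corr} and \ref{thm:untwist}}

\subsection{Invariance properties}

\begin{lma}\label{lma:homotopy}
Let $Z\subset Y$ be compact, and fix finitely many admissible windows. Any homotopy of $\Lambda_0$ and $\Lambda_1$ through invariant Lagrangian subbundles is realized near $Z$ by compactly supported invariant Hamiltonian isotopies of $L_0$ and $L_1$ which do not change $\bY$ and keep the windows admissible.
\end{lma}

\begin{proof}
We treat one Lagrangian at a time. The derivative of the homotopy is an invariant quadratic form on the moving subbundle. Extend it to invariant fibrewise quadratic forms $Q_\lambda$ on $N$, for $\lambda\in[0,1]$, and cut off outside a neighborhood of $Z$ in the base. In an invariant tubular neighborhood put $H_\lambda(\xi)=\chi(|\xi|/r)Q_\lambda(\xi)$, where $\chi$ is a bump function equal to $1$ near $0$.

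Both $H_\lambda$ and $dH_\lambda$ vanish on $Y$, so $\bY$ and its action are unchanged. With the appropriate normalization of $Q_\lambda$, the linearized flow realizes the homotopy near $Z$. Finally, $\|H_\lambda\|_{C^1}=O(r)$. As $r\to0$, the Hamiltonian chords from $L_0$ to $L_1$ converge in $C^1$ to constant paths, so their actions approach the original spectrum. This holds uniformly along the isotopy.
\end{proof}

\begin{lma}\label{lma:real}
On a polarization $E_\C$ one can choose $\nabla$ and $I_t$ so that $D_q$ is invertible for every $J_Y$-strip $q$.
\end{lma}

\begin{proof}
Complexify an invariant metric connection on $E$, and let $S$ be complex conjugation. For $R>0$, the symplectic maps $\Psi_t=e^{RtS}$ preserve $E$ and $iE$. Put $I_t=\Psi_t^{-1}i\Psi_t$. Then
\[
\Psi D_q\Psi^{-1}=\nabla_s+A,\qquad A=i(\nabla_t-RS),
\]
and $A$ is self-adjoint for each $s$. Write a section as $\xi=a+ib$, with $b=0$ at $t=0$ and $a=0$ at $t=1$. Then
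\[
\int_0^1|A\xi|^2dt=\int_0^1\big(|\nabla_t\xi|^2+R^2|\xi|^2\big)dt+R\big(|a(0)|^2+|b(1)|^2\big).
\]
The commutator $[\nabla_s,A]$ is $i$ times the curvature evaluated on $(\partial_sq,\partial_tq)$. It is bounded by a constant $C$ independent of $q$ and $R$. Integration by parts gives
\[
\|(\pm\nabla_s+A)\xi\|_{L^2}^2\ge(R^2-C)\|\xi\|_{L^2}^2.
\]
For $R^2>C$, both the Fredholm operator $\nabla_s+A$ and its adjoint are injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:untwist}(i)]
Let $\bX,\bX'$ be the triples and $\nu,\nu'$ their normal polarizations. Perturb as in Section~\ref{sec:triples}, using the same Hamiltonian on $Y$ for both, so that they are transverse. Fix $J_Y$ and $Z$ as in Section~\ref{sec:twisted}.

Add a complement of $E$ to both sides in Definition~\ref{df:pol}. We may then assume that $\nu\oplus W_\C$ is homotopic to $\nu'\oplus E'_\C$, where $W$ is a constant real representation without invariants. Replace $\bX$ by its product with $(W\otimes\C,W,iW)$. For a product Floer datum, all strips are constant in the new factor and the linearization there is invertible. So this changes neither the equivariant complex nor $\bY$. By Lemma~\ref{lma:homotopy} and (F2), we may now assume that the normal polarization of $\bX$ \emph{equals} $\nu'\oplus E'_\C$ near $Z$. The fixed intersection points are then transverse, and a further perturbation away from $Y$ makes $\bX$ transverse.

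On $\nu'\oplus E'_\C$, take $I_t$, $\nabla$ and $\iota$ to be direct sums, using Lemma~\ref{lma:real} on the second summand. Take the levels dense enough for \eqref{eq:linear}. Complete the choices on the first summand to a twisting datum for $\nu'$. On the second summand, take $B=0$ and generic maps $\eta''_j$. The result is a twisting datum for $\nu'\oplus E'_\C$.

By Lemma~\ref{lma:real}, the second component of every solution $\xi$ of \eqref{eq:tw1} vanishes. So the twisted moduli spaces of $\nu'\oplus E'_\C$ are those of $\nu'$, cut by the additional equations $\eta''_j(w(s_j))=0$. The twisted moduli spaces of $\nu'$ form a system in $X'$, by Step 2 of Section~\ref{sec:proof}, and the additional equations form a transverse cut of it with $f=0$. Proposition~\ref{prop:cut} and Theorem~\ref{thm:loc} give
\[
\THF(\bX)^I\cong HF(\bY;\nu'\oplus E'_\C)^I\cong HF(\bY;\nu')^I\cong\THF(\bX')^I.\qedhere
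\]
\end{proof}

\subsection{The quasi-Frobenius isomorphism}

For a transverse triple $\bY$, let $\bY^p$ be its Cartesian power with the cyclic action of $G$. We divide its symplectic form and its action by $p$. The fixed triple is then $\bY$, up to the change of orientation described in Lemma~\ref{lma:sign}, and the normal polarization is $\ft\otimes\rho$. The following is a filtered form of Kaledin's quasi-Frobenius isomorphism; see \cite[Lemma 3.1]{SZ}.

\begin{lma}\label{lma:power}
For windows admissible for $\bY^p$, there are isomorphisms $\THF(\bY^p)^I\cong HF(\bY)^I\otimes\hR$ which commute with comparison maps.
\end{lma}

\begin{proof}
The product of $p$ copies of a regular $J_Y$ is invariant and regular. By (F3) and the K\"unneth formula, we must compute the algebraic Tate cohomology of $CF(\bY)^{\otimes p}$ in the window $I$.

The filtered complex $CF(\bY)$ is a direct sum of complexes $P$ of two kinds: a single generator, or two generators $x,y$ with $dx=y$ and $\cA(y)<\cA(x)$. The mixed summands of the tensor power are freely permuted, so they contribute nothing. If $P$ has one generator, then $P^{\otimes p}$ is a trivial module at the same action, and it contributes $\hR$ when this action lies in $I$.

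If $P$ has two generators, then $P^{\otimes p}$ is acyclic. Its graded pieces are free $G$-modules, except for the trivial modules spanned by $y^{\otimes p}$ and $x^{\otimes p}$ at the bottom and the top. So it contributes $\hR$ if $I$ contains exactly one of $\cA(x),\cA(y)$, and zero otherwise. A comparison map between two nonzero contributions is the identity if they come from the same generator. Otherwise it factors through a window containing neither action, and so is zero. This is exactly the behavior of $H(P^I)\otimes\hR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:untwist}(ii)]
Perturb $\bX$ to be transverse, and write $\bY=\bY_1\sqcup\bY_2$ for the given decomposition. Let $\bX'=\bY_1\sqcup\bY_2^p$, where $G$ acts trivially on $\bY_1$. If $p$ is odd, we twist the orientation of $\bY_2$ by the local system of Lemma~\ref{lma:sign} before taking the power. Then $\bX'$ has fixed triple $\bY$, and its normal polarization is equivalent to $\nu$.

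The spectrum of $\bX'$ is finite. So we can move the endpoints of $I$ off it without crossing the spectrum of $\bX$. The isomorphism now follows from part (i), from (F3) applied to $\bY_1$, and from Lemmas~\ref{lma:power} and~\ref{lma:sign} applied to $\bY_2$. The inequality follows from \eqref{eq:smith}.
\end{proof}

\subsection{Correspondences}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Divide the $kp$ indices into $p$ consecutive blocks of length $k$. The fixed triple of $L^{(kp)}$ is $L^{(k)}$, with symplectic form and action multiplied by $p$. Its paths are those whose $p$-fold iterates belong to $\cP$. In case (c) this gives the stated homotopy classes.

Compare $L^{(kp)}$ with the Cartesian power of $L^{(k)}$. They have the same ambient $G$-manifold and the same first Lagrangian. Their second Lagrangians, $\Delta_{kp}$ and $(\Delta_k)^p$, differ only in the equations involving the last coordinate $y_i$ of each block. In the first, this coordinate equals the first $x$-coordinate of the next block. In the second, it equals that of its own block. On these $2p$ factors, the two Lagrangians are the graphs of the cyclic permutation $g$ of $M^p$ and of the identity.

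Along the diagonal of $M^p$, the differential of $g$ is $1\otimes g$ on $TM\otimes_\C\C^p$. For $\lambda\in[0,1]$, let $g_\lambda$ act by $e^{2\pi i\lambda a/p}$ on the eigenspace of $g$ in $\C^p$ with eigenvalue $e^{2\pi ia/p}$, where $0\le a<p$. The maps $1\otimes g_\lambda$ are unitary, commute with $G$, and fix the invariant subspace. Their graphs give a homotopy between the two normal polarizations. Hence the normal polarization of $L^{(kp)}$ is equivalent to $\ft\otimes\rho$.

The homotopy passes through graphs of linear isomorphisms, so it preserves the canonical relative spin structures of Appendix~\ref{app}. The two triples therefore induce the same orientation on $L^{(k)}$. By Lemma~\ref{lma:sign}, this orientation gives the usual Floer cohomology. Theorem~\ref{thm:untwist}(ii) completes the proof.
\end{proof}

\subsection{The twisting is necessary}

For $p=2$, the failure of the untwisted Smith inequality was observed in \cite{SS}. The following example works for all primes. It uses Weinstein's moment Lagrangian \cite{We}, and is modeled on moment Floer homology \cite{Fr} and on the coupled Morse homology of $SU(2)$ in \cite{KM}.

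\begin{proof}[Proof of Theorem~\ref{thm:untwist}(iii)]
Let $\Gamma=SU(2)$ act on $\C^2$. Its moment map $\mu$ is quadratic and vanishes only at $0$. In $X=T^*\Gamma\times(\C^2)^-\times\C^2$, with $T^*\Gamma$ trivialized by left translations, consider
\[
L_0=\{(h,0,z,z)\},\qquad L_1=\{(h,\mu(z),z,hz)\},\qquad h\in\Gamma,\ z\in\C^2.
\]
With the appropriate sign of $\mu$, both are Lagrangian. They are conical, simply connected and spin, and their intersection $\Gamma\times\{0\}$ is compact. Let $G$ act on both copies of $\C^2$ by $p$-th roots of unity. This is an exact $G$-triple, with fixed triple $(T^*\Gamma,\Gamma,\Gamma)$. The path space of the latter is simply connected, so $HF(\bY)\cong H^*(S^3)$ for every choice of signs.

Let $\psi$ be a compactly supported Hamiltonian diffeomorphism of $\C^2$ with $\psi(0)\ne0$. Applying it to the last factor moves only a compact part of $L_0$, and produces $\{(h,0,z,\psi(z))\}$. An intersection point with $L_1$ would have $\mu(z)=0$, hence $z=0$ and $\psi(0)=0$. There is no such point, so $HF(\bX)=0$.
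\end{proof}

\section{Applications and discussion}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:smith}]
Combine Theorem~\ref{thm:corr} with \eqref{eq:smith} for $k=1,p,\dots,p^{r-1}$. The intermediate windows are admissible, since iterating an orbit $p$ times multiplies its action by $p$. In case (c), the contractible class is a direct summand of the left side of Theorem~\ref{thm:corr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knot}]
It suffices to treat $r=1$, since the $p$-fold cover again satisfies the hypotheses. Indeed, a Seifert surface lifts. Moreover, if $H$ is the Alexander module over $\F_p$, then $H/(t-1)H=H_1(Q;\F_p)=0$, and so $H_1(\widetilde Q;\F_p)=H/(t-1)^pH=0$.

Take a doubly pointed Heegaard diagram of genus $n\ge3$ for $(Q,K)$, and let $S$ be its surface with the two basepoints removed. The diagram lifts to one of genus $pn$ for $(\widetilde Q,\widetilde K)$ \cite{Gr}, whose punctured surface $\widetilde S$ is an unbranched cover of $S$. The group $G$ acts on $\Sym^{pn}(\widetilde S)$ preserving the Heegaard tori. The fixed loci are $\Sym^n(S)$ and the Heegaard tori of $(Q,K)$.

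The symmetric product carries an exhausting strictly plurisubharmonic function whose K\"ahler form is of product type near the tori, and for such a form the Floer cohomology of the tori is dual to $\widehat{HFK}$ \cite{Pe,He}. Average the function over $G$ and complete a large sublevel set. The restriction to the fixed locus is of the same kind.

Both symmetric products have trivial $\pi_2$, and their fundamental groups are the first homology groups of the surfaces \cite{On}. Since $Q$ and $\widetilde Q$ are rational homology spheres, the attaching curves in each diagram are homologically independent. Hence the relative $\pi_2$ of each torus vanishes, and the components of both path spaces are simply connected. So an action functional exists, and averaging makes it invariant. The tori are spin, and the signs are unique up to isomorphism. We therefore have a $G$-triple, and it remains to compute $\nu$.

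By the Oka principle, the linking number with $K$ is represented by a holomorphic map $h\colon S\to\C^*$. Then $\widetilde S=\{(x,y)\in S\times\C^*\mid y^p=h(x)\}$. The tangent space to a symmetric product at a divisor $D$ is $H^0(\mathcal O(D)|_D)$. At the lift $\widetilde D$ of $D$ we thus have
\[
T_{\widetilde D}\Sym^{pn}(\widetilde S)=\bigoplus_{a=0}^{p-1}y^a\,T_D\Sym^n(S)\cong T_D\Sym^n(S)\otimes_\C\C[G],
\]
equivariantly and continuously in $D$. Here $\C[G]$ is the space of functions on the $p$-th roots of unity, and $y^a$ corresponds to $\zeta\mapsto\zeta^a$.

Each attaching curve bounds a disc disjoint from $K$, so $h$ has a logarithm along it. Put $y_0=\exp(\frac1p\log h)$ there. At the point $(x,\zeta y_0)$ of a lifted curve, the vector $\sum y^av_a$ has the value $\sum\zeta^ay_0^av_a$. So the tangent space to the lifted torus is obtained from $TK_i\otimes\R[G]$ by multiplying the $a$-th summand by $y_0^{-a}$, separately at each point of $D$. Multiplication by $\exp(-\frac{\lambda a}p\log h)$, for $\lambda\in[0,1]$, connects these two subbundles through invariant totally real ones, and fixes the summand $a=0$. Hence $\nu$ is equivalent to $\ft\otimes\rho$, and Theorem~\ref{thm:untwist}(ii) applies.
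\end{proof}

We close with two limitations. First, when $L$ is a graph, we do not identify the isomorphism of Theorem~\ref{thm:corr} with the one given by the pants product. Second, we use the absence of bubbling in an essential way, since the action jumps when a bubble forms. Our results therefore do not include the theorems of \cite{Sh,BX} on Hamiltonian diffeomorphisms in the presence of holomorphic spheres, and we leave that case open for correspondences.

\appendix
\section{Orientations and signs}\label{app}

Here $p$ is odd. A \emph{coherent orientation} $\fo$ of a triple assigns a $\Z/2\Z$-graded orientation line to each path in $\cP$ equipped with a nondegenerate asymptotic operator. To each Cauchy--Riemann operator $D$ along a strip connecting two such objects, it assigns a graded isomorphism $|\det D|\otimes o_+\cong o_-$. These must be continuous in $D$ and compatible with gluing. Two coherent orientations with the same parities differ by a local system of signs on $\cP$. Trajectories are oriented by combining $\fo$ with the Morse orientations on $S^\infty$, as in \cite[Appendix A]{SZ}. Since $p$ is odd, $G$ acts trivially on the line of a fixed generator.

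Orientations of the $L_i$, together with spin structures on $TL_i\oplus F$ for an oriented bundle $F$ on $X$, determine a coherent orientation \cite[Chapter 8]{FOOO}. Its value on a strip depends only on the bundle data along that strip. If $F$ is equivariant and the spin structures are invariant up to isomorphism, then $G$ lifts to them uniquely, again because its order is odd. For $L^{(k)}$ we take $F=\mathrm{pr}_1^*T(M^k)$. The Lagrangian $L^k$ has the product structure. For a graph, such as $\Delta_k$ or the $L$ of case (b), the relevant bundle is $F\oplus F$, which has a canonical spin structure. In case (c) we transport this structure along the isotopy.

Fix an element of $\R[G]$ which acts as a complex structure on every nontrivial irreducible real representation. Along a strip $q$ in $Y$, an invariant Cauchy--Riemann operator splits as $D^Y\oplus D^N$. The operator $D^N$ commutes with $\R[G]$, so it is complex linear for this structure. It thus has even index and a canonical orientation, continuous and compatible with gluing. Dividing by this orientation defines the \emph{induced orientation} of $\bY$. The same complex orientations identify the lines obtained from different invariant normal asymptotic operators. By continuity, the induced orientation is unchanged by invariant homotopies of the normal data.

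The linearization of the equations for $(q,\xi)$ in Section~\ref{sec:twisted} deforms to $D^Y\oplus D_q$ by scaling $B$ and $\xi$ to zero. We orient it by the orientation of $\bY$ and the complex orientation of $D_q$. By construction, this agrees with the orientation coming from $X$ in Section~\ref{sec:proof}.

\begin{lma}\label{lma:sign}
There is a local system of signs $\kappa$ on the path space of $\bY$ such that, for every $\fo$, the product orientation on $\bY^p$ induces $\fo\otimes\kappa$ on the diagonal. The orientations $\fo$ and $\fo\otimes\kappa$ give the same Floer cohomology in every window.
\end{lma}

\begin{proof}
The parities agree because $p$ is odd. Consider an operator $D$ along a loop in the path space, with the same asymptotics at both ends. Its index $\mu$ is even. For an oriented vector space $T$ of even dimension $\mu$, the product orientation of $T\otimes\R^p$ does not depend on the basis of $\R^p$. The orientation of $T\oplus iT$ as a sum differs from its complex orientation by $(-1)^{\mu/2}$. Apply this to the kernel and cokernel of $D$, stabilized to have even dimension. Since $\rho$ is a sum of $m=(p-1)/2$ planes, the monodromy of $\kappa$ is $(-1)^{m\mu/2}$, independently of $\fo$.

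Represent parities by $|x|\in\{0,1\}$. The integer $\half(\ind D+|x_+|-|x_-|)$ is additive under gluing, and equals $\mu/2$ on loops. So, after changing the signs of some generators, twisting by $\kappa$ leaves the differential unchanged on even generators and multiplies it by $(-1)^m$ on odd generators. This changes neither its kernel nor its image, in any window.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHM} A.~Alishahi, K.~Hendricks, C.~Y.~Mak, \emph{Symmetries of symplectic Khovanov--Rozansky homology}, arXiv:2611.23437.
\bibitem{BSWX} S.~Bai, E.~Shelukhin, N.~Wilkins, G.~Xu, \emph{Quantum Steenrod powers and Hamiltonian maps}, arXiv:2607.25960.
\bibitem{BX} S.~Bai, G.~Xu, \emph{Integral Hamiltonian Floer theory: Foundations}, arXiv:2606.15847.
\bibitem{BLM} E.~Bao, T.~Lawson, C.~Y.~Mak, \emph{Localization of Lagrangian Floer homology for $\Z_p$-actions}, arXiv:2610.14468.
\bibitem{tD} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.
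\bibitem{FHS} A.~Floer, H.~Hofer, D.~Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
\bibitem{Fr} U.~Frauenfelder, \emph{The Arnold--Givental conjecture and moment Floer homology}, Int. Math. Res. Not. (2004).
\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem{FOOO2} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Exponential decay estimates and smoothness of the moduli space of pseudoholomorphic curves}, Mem. Amer. Math. Soc. (2024).
\bibitem{Gr} J.~E.~Grigsby, \emph{Knot Floer homology in cyclic branched covers}, Algebr. Geom. Topol. 6 (2006).
\bibitem{He} K.~Hendricks, \emph{A rank inequality for the knot Floer homology of double branched covers}, Algebr. Geom. Topol. 12 (2012).
\bibitem{KM} P.~Kronheimer, T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.
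\bibitem{La} T.~Large, \emph{Equivariant Floer theory and double covers of three-manifolds}, arXiv:1910.12119.
\bibitem{On} B.~Ong, \emph{The homotopy type of the symmetric products of bouquets of circles}, Internat. J. Math. 14 (2003).
\bibitem{Pe} T.~Perutz, \emph{Hamiltonian handleslides for Heegaard Floer homology}, Proceedings of the G\"okova Geometry-Topology Conference 2007.
\bibitem{Re} S.~Rezchikov, \emph{Cyclotomic structures in symplectic topology}, arXiv:2405.18370.
\bibitem{Se} P.~Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015), 942--1007.
\bibitem{SS} P.~Seidel, I.~Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010).
\bibitem{Sh} E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. 195 (2022).
\bibitem{SZ} E.~Shelukhin, J.~Zhao, \emph{The $\Z/p\Z$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021), 1101--1188.
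\bibitem{Si} J.-C.~Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.
\bibitem{We} A.~Weinstein, \emph{Symplectic geometry}, Bull. Amer. Math. Soc. 5 (1981).
\end{thebibliography}

\end{document}
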